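\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\St}{\mathrm{St}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FP}{FP}
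\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Vertex operator algebras of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a vertex operator algebra to a simply laced simple Lie algebra, an automorphism
of its Dynkin diagram, and a conjugacy class of $SL_2(\Z)$ of trace greater than two.
It is obtained by gluing a closed chain of principal $W$-algebras at irrational levels.
Rationality and $C_2$-cofiniteness are proved in every case, by an argument independent
of the type. The resulting modular tensor category resembles the representation theory of
a finite group of Lie type, with the order of the field replaced by a real quadratic unit.
We compute its dimension and obtain analogues of the Steinberg and
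Deligne--Lusztig representations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Call a vertex operator algebra strongly rational if it is simple, self-dual, rational,
$C_2$-cofinite, and of CFT-type. Its modules then form a modular tensor category \cite{H08}.
The standard examples come from lattices and affine Lie algebras through commutants,
orbifolds, reductions, and extensions, and a basic problem is to find what else exists.
The $\Z_{2k}$-code vertex operator algebras of Yamada and Yamauchi \cite{YY} are of the
standard kind. Their construction starts from a sum of chains of Virasoro modules
\[
  L(c_1, h_{i_1, i_2}) \otimes L(c_2, h_{i_2, i_3}) \otimes \cdots
  \otimes L(c_{k-1}, h_{i_{k-1}, i_k})
\]
in a lattice vertex operator algebra. Write $c_s = 13 - 6(t_s + t_s^{-1})$ with
$t_s = (s+2)/(s+3)$. Two adjacent factors can be glued along their common label because
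$t_s + t_{s+1}^{-1} = 2$ is an integer.

In this paper, we close such a chain into a cycle, and we replace the Virasoro algebra by
the principal $W$-algebra of a simply laced simple Lie algebra $\g_0$.
Let $b_i \ge 2$, $i \in \Z_n$, be integers not all equal to $2$. Such cycles parametrize the
conjugacy classes of $SL_2(\Z)$ of trace greater than two. The equations
\begin{equation}\label{eq:t}
  t_i + t_{i+1}^{-1} = b_i, \qquad t_i > 1,
\end{equation}
have a unique solution. The $t_i$ are quadratic irrationals, and $\ve = t_1 \cdots t_n$ is
the larger eigenvalue of the class. For a diagram automorphism $\sigma_0$ of $\g_0$, we consider
\[
  V = \bigoplus_{\lambda_1, \ldots, \lambda_n}
  T^{t_1}_{\lambda_1, \sigma_0\lambda_n} \otimes T^{t_2}_{\lambda_2, \lambda_1}
  \otimes \cdots \otimes T^{t_n}_{\lambda_n, \lambda_{n-1}}.
\]
Here the $\lambda_i$ are dominant elements of the root lattice, and the $T^t_{\lambda,\mu}$
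are the modules of Arakawa and Frenkel \cite{AF}. The sum is infinite, and none of the
$W$-algebras involved is rational or $C_2$-cofinite.

Our main result is that \emph{$V$ is strongly rational for every $\g_0$, every $\sigma_0$,
and every cycle} (Theorems \ref{thm:C2} and \ref{thm:rational}).
Let $G(x)$ be the polynomial whose value at a prime power is the order of the finite
reductive group of type $(\g_0, \sigma_0)$, and let $f_0$ be the determinant of the Cartan
matrix of $\g_0$. The category of $V$-modules has Frobenius--Perron dimension
\[
  f_0^{\,n}\, \ve^{-\dim \g_0}\, G(\ve)^2,
\]
and it has a pseudo-unitary Galois conjugate (Theorem \ref{thm:dim}).
Thus each of the series $A_\ell$, ${}^2A_\ell$, $D_\ell$, ${}^2D_\ell$, ${}^3D_4$, $E_6$,
${}^2E_6$, $E_7$, $E_8$ gives infinitely many modular tensor categories for every real
quadratic field. The module of least conformal weight has the dimension of the Steinberg
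representation, evaluated at $\ve$. We also determine the irreducible modules in general
position and their $S$-matrix. Their dimensions are the degrees of the representations of
Deligne and Lusztig \cite{DL}, evaluated at $\ve$ (Theorem \ref{thm:DL}).
We do not classify the remaining irreducible modules.

For $\g_0 = \mathfrak{sl}_2$ and $n = 1$, algebras of this form go back to the parabolic
models of Flohr \cite{Fl}. Evans \cite{Ev} and Evans and Riesen \cite{ER} recently realized
non-unitary Haagerup--Izumi categories by vertex operator algebras. In particular,
\cite{ER} proves the regularity of a cyclic Virasoro extension of central charge $-5n$,
which is our central charge for $\mathfrak{sl}_2$ and the cycle $(3, \ldots, 3)$.
Unitary realizations of the Haagerup center are compared in \cite{DJX}.
The gluing of $W$-algebras along an integer is taken from \cite{CG, FG}.
Our proof relies on the tensor equivalence of Creutzig, Dhillon, and Nakatsuka \cite{CDN}
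and on the rigidity theorem of McRae \cite{M26}.

We use neither explicit singular vectors nor minuscule weights, which do not exist for $E_8$.
A nonzero point of the associated variety would give one conformal block two incompatible
rates of exponential growth. This proves $C_2$-cofiniteness.
A monodromy argument then shows that only one irreducible module has least conformal weight.
Finally, the conjugation $\ve \mapsto \ve^{-1}$ relates that module to a simple current,
and this forces $V$ to be projective.

Section \ref{sec:prelim} collects facts on $W$-algebras, and Section \ref{sec:V} defines $V$.
The three steps just described occupy Sections \ref{sec:C2}, \ref{sec:top},
and \ref{sec:rational}. Section \ref{sec:DL} treats the modules in general position.
The growth of the conformal block is estimated in Appendix \ref{app}.

We write $\boxtimes$ for fusion products, $q = e^{2\pi\sqrt{-1}\tau}$, and
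$\ch_M = \Tr_M q^{L(0) - c/24}$. Modules are grading-restricted generalized modules.

\section{Preliminaries}\label{sec:prelim}

In this section, $\g$ is a simply laced semisimple Lie algebra of rank $r$, with Cartan
subalgebra $\h$, Weyl group $W$, Weyl vector $\rho$, root lattice $Q$, and weight lattice $P$.
Roots have square norm $2$. The dominant elements form $Q_+ \subset P_+$.
We denote by $E_\lambda$ the irreducible $\g$-module of highest weight $\lambda$, and by
$E_{\lambda^*}$ its dual. Let $t$ be an operator on $\h$ which is an irrational scalar
$t_i > 1$ on the $i$-th simple factor, and set $\Gamma = t^{1/2}Q \oplus t^{-1/2}Q$.
For $a \in \h$, define characters of $Q$ by
\[
  \e_a^{\pm}(\al) = \exp\big(2\pi\sqrt{-1} \la a, t^{\pm 1/2}\al \ra\big).
\]

\subsection{Principal $W$-algebra $\WW$}\label{subsec:W}

Let $\WW$ be the tensor product of the principal $W$-algebras of the simple factors at the
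levels $k_i + h^\vee = t_i^{-1}$. For a $\WW$-module $M$ and $j = 1, 2$, let $C_jM$ be the
span of the $v_{(-j)}u$ with $\wt v > 0$. Let $M^0$ be a graded complement of $C_1M$.
The following facts are known.

(1) $\WW$ is a simple conformal subalgebra of a Heisenberg vertex operator algebra of rank $r$,
with $\WW_1 = 0$ and $c = r - 12|(t^{1/2} - t^{-1/2})\rho|^2$.
The graded algebra $\gr \WW$ for the filtration of \cite{Li} is a polynomial ring.
The Zhu algebra $A(\WW)$ and $R_\WW = \WW/C_2\WW$ are both $\C[\h]^W$ \cite{Ar07}.
If $p_v \in A(\WW)$ is the image of a homogeneous $v$, then its image $\bar v \in R_\WW$ is
the part of $p_v$ of degree $\wt v$. We label Fock modules so that $\pi_a$ has highest weight
$a \in \h$. The conformal weight of $\pi_a$ is $h_{\min} + \la a, a \ra/2$, where
$h_{\min} = (c - r)/24$.

(2) For $\lambda, \mu \in P_+$, let
$a_{\lambda,\mu} = t^{1/2}(\lambda + \rho) - t^{-1/2}(\mu + \rho)$.
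The top level of $\pi_{a_{\lambda,\mu}}$ generates an irreducible module $T_{\lambda,\mu}$.
We have $T_{0,0} = \WW$, and in the Grothendieck group \cite{AF}
\begin{equation}\label{eq:T}
  [T_{\lambda,\mu}] = \sum_{w \in W} (-1)^w
  [\pi_{t^{1/2}(\lambda + \rho) - t^{-1/2}w(\mu + \rho)}].
\end{equation}

(3) $T_{\lambda,0}$ is the Drinfeld--Sokolov reduction of the Weyl module with top level
$E_\lambda$. Restriction to the Slodowy slice $\mathcal S \cong \h/W$ gives
$T_{\lambda,0}/C_2T_{\lambda,0} \cong \C[\mathcal S] \otimes E_\lambda$ \cite{Ar15}.
The Feigin--Frenkel duality $t \leftrightarrow t^{-1}$ exchanges the two labels \cite{AF}.

(4) The $C_1$-cofinite modules form a vertex tensor category \cite{H25}.
The direct sums of the $T_{\lambda,0}$ form a braided tensor category equivalent to that of
the finite dimensional $U_{\mathsf q}(\g)$-modules, where
$\mathsf q = e^{\pi\sqrt{-1}t_i}$ on the $i$-th factor \cite{CDN, KL}.
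The same holds for the $T_{0,\mu}$ with $t_i^{-1}$ in place of $t_i$.

(5) If $a'$ is the highest weight of a composition factor of $\pi_a$, then
$a' \in W(a + \Gamma)$ and $W\e^\pm_{a'} = W\e^\pm_a$.
The module $\pi_a$ is irreducible unless a reflection fixes $a$ modulo $\Gamma$.
This is the Kac--Kazhdan linkage principle, transported by the exact reduction functor of
\cite{Ar07}. As in category $\mathcal O$, every module is a direct sum of blocks on which
these invariants are constant. We need (5) only in Section \ref{sec:DL}.

\subsection{Fusion products and bimodules}\label{subsec:fusion}

Let $x \in \h$, and let $\chi$ be a linear function on a $\WW$-module $N$ with
$\chi(v_{(-1)}u) = \bar v(x)\chi(u)$ for $v \in \WW$. Apply $\chi$ to a product of
intertwining operators with values in $N$, where $u_i \in M_i$ is inserted at $z_i$.
The result $F(u_1, \ldots, u_k)$ is a formal sum of functions $F_m$, one for each weight $m$
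of $N$. The residue theorem gives
\begin{equation}\label{eq:Ward}
  F(\ldots, v_{(-1)}u_i, \ldots) = \bar v(x) F
  + \sum_{j \ne i} \sum_{p \ge 0} \frac{F(\ldots, v_{(p)}u_j, \ldots)}{(z_i - z_j)^{p+1}}.
\end{equation}
By induction on the total weight, $F$ is determined by its restriction to
$M_1^0 \otimes \cdots \otimes M_k^0$. The case $x = 0$ gives the inequality
$\dim (M_1 \boxtimes M_2)^0 \le \dim M_1^0 \dim M_2^0$ of Nahm \cite{Na}.

\begin{lemma}\label{lem:fusion}
We have $T_{\lambda,0} \boxtimes T_{0,\mu} \cong T_{\lambda,\mu}$, and
$T_{\lambda,\mu}/C_2T_{\lambda,\mu}$ is a free $R_\WW$-module of rank
$D = \dim E_\lambda \dim E_\mu$.
\end{lemma}

\begin{proof}
Suppose that $M \to M'$ is surjective and
$\liminf_{q \to 1} \ch_{M'}/\ch_\WW \ge \dim M^0$. Consider the surjections
$\gr\WW \otimes M^0 \to \gr M \to \gr M'$. A nonzero element of the kernel would generate a
free submodule, and the limit would be at most $\dim M^0 - 1$.
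Hence $M \cong M'$, and $\gr M$ is free.
By \eqref{eq:T}, $\ch_{T_{\lambda,\mu}}/\ch_\WW$ tends to $D$.
With Nahm's inequality, this shows in particular that the products in (4) are the fusion
products among all $C_1$-cofinite modules.

Now let $M = T_{\lambda,0} \boxtimes T_{0,\mu}$, so that $\dim M^0 \le D$.
The Heisenberg intertwining operator gives a map $M \to \pi_{a_{\lambda,\mu}}$ whose image
contains $T_{\lambda,\mu}$. By the above it is injective. So the top level of $M$ is one
dimensional and generates $T_{\lambda,\mu}$. Since $M$ is rigid, its contragredient is
$T_{\lambda^*,0} \boxtimes T_{0,\mu^*}$, which has the same property.
Thus $T_{\lambda,\mu}$ is a direct summand of $M$. Applying the first paragraph to the
projection proves the lemma.
\end{proof}

Let $\DD$ be the category of finite direct sums of the $T_{\lambda,\mu}$ with
$\lambda, \mu \in Q_+$. Let $\CC_1$ and $\CC_2$ be the subcategories with $\mu = 0$ and
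$\lambda = 0$, respectively. The monodromy of $T_{\lambda,0}$ and $T_{0,\mu}$ is
$e^{-2\pi\sqrt{-1}\la \lambda, \mu \ra} = 1$. Hence $\DD$ is the Deligne product of the
braided categories $\CC_1$ and $\CC_2$.

For $M \in \DD$, let $A(M)$ be the Frenkel--Zhu bimodule \cite{FZ}, and set
\[
  \FF_a(M) = (A(M) \otimes_{A(\WW)} \C_a)^*, \qquad
  M_x = (M/C_2M) \otimes_{R_\WW} \C_x.
\]
Explicitly, $\FF_a(M)$ consists of the linear functions $\xi$ on $M$ such that
\begin{equation}\label{eq:Fa}
  \xi\big(\mathrm{Res}_{y=1}\, y^{\wt v - 1} f(y) Y(v, y-1)u\big) = -f(0)\, p_v(a)\, \xi(u)
\end{equation}
for $v \in \WW$ and $f \in (y-1)^{-1}\C[(y-1)^{-1}]$.

\begin{lemma}\label{lem:spec}
Let $M = T_{\lambda,\mu} \in \DD$. Let $s$ run over the $D$ vectors
$t^{1/2}\al - t^{-1/2}\beta$, where $\al$ and $\beta$ are the weights of $E_\lambda$ and
$E_\mu$ counted with multiplicity.

\textup{(1)} $A(M)$ is a free right module on $M^0$. If $T = T_{\lambda',\mu'}$ with
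$\lambda', \mu' \in Q_+$ far from the walls, then
$\FF_{a_{\lambda',\mu'}}(M) = \bigoplus_{T'} \Hom(M \boxtimes T, T')$,
the sum being over the irreducible objects of $\DD$.
These points $a_{\lambda',\mu'}$ are dense in $\h_\R$.

\textup{(2)} The joint eigenvalues of the left action of $A(\WW)$ on $\FF_a(M)$ are the
points $a + s$, with multiplicity.

\textup{(3)} The eigenvalues of $L(-1)$ on $M_x$ are the numbers $\la x, s \ra$.
\end{lemma}

\begin{proof}
Density follows from Kronecker's theorem. At such a point $a$, the module $M \boxtimes T$
is a sum of $D$ irreducible modules of highest weights $a + s$.
The top level matrix coefficients of the intertwining operators give $D$ independent
elements of $\FF_a(M)$. Since $A(M)$ is generated by $M^0$, the assertion (1) follows.
The coefficients of characteristic polynomials are polynomial in $a$, so (2) extends from the
dense set to $\h$. In particular, the operator
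$u \mapsto \omega * u - u * \omega = (L(-1) + L(0))u$ has eigenvalues
$\la a, s \ra + |s|^2/2$. The top degree part of its characteristic polynomial gives (3).
\end{proof}

Suppose that the $M_i$ in \eqref{eq:Ward} lie in $\DD$, and regard $F$ as a vector in the dual
of $\bigotimes M_i^0 = \bigotimes (M_i)_x$. The $L(-1)$-derivative property gives
\begin{equation}\label{eq:PDE}
  \partial F/\partial z_i = (A_i + B_i)F.
\end{equation}
Here $A_i$ is the transpose of $L(-1)$ on $(M_i)_x$, and $B_i$ is a polynomial in the
$(z_j - z_l)^{-1}$ without constant term. Each $F_m$ is homogeneous in $z$. So Euler's identity
and \eqref{eq:PDE} give a recursion $mF_m = \sum_{j=0}^{J} P_j(z)F_{m-j}$, with holomorphic
$P_j$ independent of $m$. Therefore $\sum_m F_m$ converges locally uniformly on the universal
cover of the configuration space.

\section{Vertex operator algebra $V$}\label{sec:V}

From now on $\g = \g_0^{\oplus n}$, where $\g_0$ has rank $\ell$, and the $t_i$ are given by
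\eqref{eq:t}. Let $b$ be the operator on $\h$ with scalars $b_i$, and let
\[
  \sigma(\lambda_1, \ldots, \lambda_n) = (\sigma_0\lambda_n, \lambda_1, \ldots, \lambda_{n-1}).
\]
Then $t + \sigma^{-1}t^{-1}\sigma = b$. For $w \in W$, set
\[
  J_w = t^{1/2} - t^{-1/2}w\sigma, \qquad \Lambda_w = J_wQ.
\]
Since $t_i > 1$, the operator $J_w$ is invertible. Moreover,
$|J_w\lambda|^2 = \la \lambda, b\lambda \ra - 2\la \lambda, w\sigma\lambda \ra$, so
$\Lambda_w$ is a positive definite even lattice. Its dual lattice is
\begin{equation}\label{eq:dual}
  \Lambda_w^\circ = \{ a \in \h \mid \e_a^+ = \e_a^- \circ w\sigma \} \subset \h_\R.
\end{equation}

Let $V^\lambda = T_{\lambda,\sigma\lambda}$, and define
\[
  V = \bigoplus_{\lambda \in Q_+} V^\lambda, \qquad
  U = \bigoplus_{\lambda \in (\rho + Q) \cap P_+} V^\lambda.
\]
The conformal weight of $V^\lambda$ is
\begin{equation}\label{eq:weight}
  \tfrac12 |J_1\lambda|^2 + \la \lambda, (b-2)\rho \ra.
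\end{equation}
It is a positive integer for $0 \ne \lambda \in Q_+$, and it is constant modulo $\Z$ on each
coset of $Q$.

By \eqref{eq:t}, the quantum parameter of the $(i+1)$-st factor of $\CC_2$ is
$\pm\mathsf q^{-1}$, where $\mathsf q$ is that of the $i$-th factor of $\CC_1$.
The sign is removed by the usual twist with a bicharacter of the even lattice $Q$ whose
commutator is $(-1)^{\la \al, \beta \ra}$; compare \cite{Mo}. This twist identifies the braided
categories of modules with weights in $Q$, together with their actions on the modules with
weights in any other coset. Hence there is a braid-reversing equivalence $\CC_1 \to \CC_2$.
Let $\bar X$ be the dual of the image of $X$. After composing with a diagram automorphism,
we may assume that $\bar T_{\lambda,0} = T_{0,\sigma\lambda}$.

Thus $V$ is the canonical algebra of this equivalence, which is a simple commutative
algebra \cite{CKM}. It comes with dinatural maps $i_X : X \boxtimes \bar X \to V$, and the
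product of $i_X$ and $i_{X'}$ is $i_{X \boxtimes X'}$. In particular,
\begin{equation}\label{eq:product}
  V^\nu \subset V^\lambda \cdot V^\mu \quad \text{if } E_\nu \subset E_\lambda \otimes E_\mu.
\end{equation}
The same formula makes $U$ a module for this algebra. It is local, as its twist is a scalar.
Commutative algebras with trivial twist are vertex operator algebra extensions, and their
local modules are modules \cite{CMY}. Finally, $L(1)V_1 = 0$ because $\WW_1 = 0$.
We have obtained the following proposition.

\begin{proposition}\label{prop:V}
$V$ is a simple self-dual vertex operator algebra of CFT-type with central charge
$\ell\big(n - h^\vee(h^\vee + 1)\sum_i (b_i - 2)\big)$, and $U$ is a $V$-module.
\end{proposition}

For $\mu = \sigma\lambda$, the right hand side of \eqref{eq:T} is a $W$-invariant function of
$\lambda + \rho$ which vanishes on the walls. Since $2\rho \in Q$, it follows that
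\begin{equation}\label{eq:chU}
  [U] = \frac{1}{|W|} \sum_{w \in W} (-1)^w \sum_{a \in \Lambda_w} [\pi_a].
\end{equation}
The same formula holds for $V$ with $J_w\rho + \Lambda_w$ in place of $\Lambda_w$.
Note that $\ch_{\pi_a} = q^{|a|^2/2}/\eta^r$.

Let $\bar w$ be the restriction of $(w\sigma)^n$ to the first factor of $\h$.
It runs uniformly over the coset $W(\g_0)\sigma_0$, and $\det \bar w = (-1)^w \det\sigma_0$.
The reciprocal of the covolume of $\Lambda_w$ is
\begin{equation}\label{eq:delta}
  \delta_w = f_0^{-n/2}\, \ve^{\ell/2} / \det(\ve - \bar w).
\end{equation}
Choose basic invariants of $W(\g_0)$ of degrees $d_j$ which are eigenvectors of $\sigma_0$,
with eigenvalues $\zeta_j$. Let $N_0$ be the number of positive roots of $\g_0$, so that
$G(x) = x^{N_0}\prod_j (x^{d_j} - \zeta_j)$. Molien's formula for anti-invariants and for
invariants gives
\begin{equation}\label{eq:Molien}
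  \kappa := \frac{1}{|W|}\sum_w (-1)^w \delta_w
  = \frac{\ve^{\dim\g_0/2}}{f_0^{\,n/2}\, G(\ve)} > 0,
  \qquad \frac{1}{|W|}\sum_w \delta_w = \ve^{N_0}\kappa.
\end{equation}
By Poisson summation, $\ch_V(-1/\tau)$ and $\ch_U(-1/\tau)$ are $q$-series with leading term
$\kappa q^{-r/24}$.

\section{$C_2$-cofiniteness of $V$}\label{sec:C2}

In this section, we show that the $C_2$-algebra $R_V$ is finite over $R_\WW$ and is supported
at the origin of $\h/W$.

\begin{lemma}\label{lem:finite}
$R_V$ is a finitely generated $R_\WW$-module.
\end{lemma}

\begin{proof}
Let $M$ be the sum of the $V^\lambda$ over a finite set of nonzero generators of the monoid
$Q_+$, and let $H$ bound the weights in $M^0$. Let $\chi$ be a linear function on $V_m$ which
vanishes on $C_2(V)$ and on $v_{(-1)}V$ for all $v \in \WW$ of positive weight.
By the graded Nakayama lemma, it suffices to show that $\chi = 0$ for large $m$.

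A coefficient of $Y(u_1,z_1)\cdots Y(u_k,z_k)\1$ of weight greater than $\sum_i \wt u_i$ lies in
$C_2(V)$ \cite{Li}. So if $m > kH$, then $\chi$ annihilates these products for $u_i \in M^0$.
By \eqref{eq:Ward} it does so for all $u_i \in M$. By \eqref{eq:product}, $\chi$ vanishes on
$V^\lambda$ whenever $\lambda$ is a sum of $k$ generators.
On the other hand, if $V^\lambda \cap V_m \ne 0$, then $|\lambda| = O(\sqrt m)$ by
\eqref{eq:weight}, and $\lambda$ is a sum of $O(\sqrt m)$ generators.
Hence $\chi = 0$ for large $m$.
\end{proof}

\begin{theorem}\label{thm:C2}
$V$ is $C_2$-cofinite.
\end{theorem}

\begin{proof}
Otherwise, by Lemma \ref{lem:finite}, there is an algebra homomorphism $\chi : R_V \to \C$
whose restriction to $R_\WW$ is evaluation at some $x \ne 0$. Using the grading and the action
of $W$, we may assume that $x' = \re x$ is nonzero and dominant.
Take a simple factor in which the component of $x'$ is longest. In that factor choose
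$\lambda \in Q_+$ nearly parallel to this component and in the same face of the dominant
chamber. Since all $t_i > 1$, we can arrange that
\begin{equation}\label{eq:gap}
  \la \lambda, t^{1/2}x' \ra > \varrho := \la \sigma\lambda, t^{-1/2}x' \ra.
\end{equation}
Moreover, $\la \al, x' \ra < \la \lambda, x' \ra$ for every weight $\al \ne \lambda$
of $E_\lambda$.

Let $X = T_{\lambda,0}$ and $N = V^{\lambda^*} = X^* \boxtimes \bar X^*$.
The product of $V$ gives a morphism $X \boxtimes \bar X \boxtimes N \to V$.
Let $F(z_1,z_2)$ be the corresponding solution of \eqref{eq:PDE}, with the three modules at
$z_1$, $z_2$, $0$. On the domain $0 < |z_1 - z_2| < |z_2|$, its components are
\[
  \chi\big(Y(\YY(u, z_1 - z_2)u', z_2)u''\big),
\]
where $\YY$ has values in $V^\lambda$. These are Laurent series in $z_1 - z_2$ and $z_2$.
They contain no positive power of $z_2$, because $\chi$ vanishes on $C_2(V)$.
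Therefore $F(z_1, z_1 - 1)$ is bounded as $z_1 \to +\infty$.

Keep $z_1$ fixed, and move $z_2$ along the real axis from $z_1 - 1$ to $1$.
By Lemma \ref{lem:spec}, the eigenvalues of $-A_2$ have real part at most $\varrho$.
The integral of $\|B_2\|$ along the path is $O(\log z_1)$. So for every $\epsilon > 0$,
Gronwall's inequality gives
\begin{equation}\label{eq:upper}
  F(z_1,z_2) = O(e^{(\varrho + \epsilon)z_1})
\end{equation}
at $z_2 = 1$. The estimate persists when $z_2$ goes around the unit circle a bounded number of
times. By \eqref{eq:Ward} it holds for arbitrary $u$, $u'$, $u''$.

For $|z_2| < |z_1|$, the components of $F$ are $\chi(\YY_1(u,z_1)\YY_2(u',z_2)u'')$, where the
coefficients of $\YY_2$ span $\bar X \boxtimes N$. The exponents of $z_2$ lie in finitely many
classes modulo $\Z$. Separating the classes by monodromy and using Cauchy's formula, we see that
$\chi(\YY_1(u,z_1)k)$ satisfies the bound \eqref{eq:upper} for every $k \in \bar X \boxtimes N$.

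The restriction of $\YY_1$ to the summand $X^*$ of $\bar X \boxtimes N$ has values in $\WW$,
which is the only summand of $V$ in $\CC_1$. It is nonzero. Indeed, by \eqref{eq:product} the
component $V^\lambda \boxtimes V^{\lambda^*} \to \WW$ of the product is a nonzero multiple of the
product of the evaluation maps of $X$ and $\bar X$.
Proposition \ref{prop:growth} now gives $\la \lambda, t^{1/2}x' \ra \le \varrho$, contrary to
\eqref{eq:gap}.
\end{proof}

\section{Top levels of irreducible $V$-modules}\label{sec:top}

A $V$-module need not be $C_1$-cofinite over $\WW$, so the braiding of $\DD$ does not apply to
it. In this section, we transfer what we need from $\DD$ by analytic continuation in the
highest weight.

\subsection{Annular morphisms}

Let $\gamma_{M_1,M_2}$ be the automorphism of $M_1 \boxtimes M_2 \boxtimes T$ given by the
double braiding of $M_1$ with $M_2 \boxtimes T$. An \emph{annular morphism} $M \to M'$ of $\DD$
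is a transformation $M \boxtimes T \to M' \boxtimes T$, natural in $T \in \DD$, which is a
linear combination of composites of morphisms of $\DD$ and of the $\gamma^{\pm1}$.
We use the same term for $\CC_1$ and $\CC_2$. Annular morphisms $f$ of $\CC_1$ and $g$ of
$\CC_2$ give commuting annular morphisms $f \boxtimes 1$ and $1 \boxtimes g$ of $\DD$.

\begin{lemma}\label{lem:annular}
An annular morphism $f : M \to M'$ induces maps $\FF_a(M') \to \FF_a(M)$, $\xi \mapsto \xi f$,
holomorphic in $a \in \h$. They respect composition and the left action of $A(\WW)$.
The map induced by $\gamma_{M_1,M_2}$ is the monodromy of $\xi(\YY(u, z-1)u')$ along a circle
$|z| = 1 + \epsilon$, where $\YY$ is the universal intertwining operator for
$M_1 \boxtimes M_2$.
\end{lemma}

\begin{proof}
Let $\xi \in \FF_a(M_1 \boxtimes M_2)$. Expanding in powers of $z - 1$, we see that the series
$\xi(\YY(u,z-1)u')$ satisfies \eqref{eq:Fa} with residues at both $z$ and $1$, for rational
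functions with poles at these points and vanishing at infinity.
Use $(y-z)^{-1}$ and $(y-1)^{-1}$ to lower the weights of $u$ and $u'$.
This yields a linear differential equation on $(M_1^0 \otimes M_2^0)^*$ with coefficients in
$\C[\h][z^{\pm1}, (z-1)^{-1}]$. In each step the order of the pole at $z = 1$ is at most the
loss of weight. Hence the equation has a simple pole at $z = 1$ once each component is
multiplied by $(z-1)^{\wt u + \wt u'}$. So the series converges, locally uniformly in $a$.

The series determines $\xi$, and $\dim \FF_a(M_1 \boxtimes M_2) = \dim M_1^0 \dim M_2^0$.
Thus all solutions arise in this way, and monodromy is an automorphism of
$\FF_a(M_1 \boxtimes M_2)$ holomorphic in $a$. At the points in Lemma \ref{lem:spec} (1) it is
composition with $\gamma_{M_1,M_2}$, by the definition of the braiding.
Every relation among annular morphisms holds at these points, and so does commutation with
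$A(\WW)$. By density, they hold for all $a$.
\end{proof}

The annular endomorphisms of the unit of $\CC_1$ are spanned by the quantum traces of double
braidings, that is, by the standard central elements of $U_{\mathsf q}(\g)$.
By the Harish-Chandra isomorphism and density, they act on $\FF_a(\WW) = \C$ by exactly the
functions $p(\e_a^+)$ with $p \in \C[Q]^W$. For $\CC_2$ the same holds with $\e_a^-$.

\begin{lemma}\label{lem:PRV}
Let $X = T_{\lambda,0} \in \CC_1$, and let $d$ be the dimension of the zero weight space of
$E_\lambda$. There are annular morphisms $f_i : \WW \to X$ and $f_i' : X \to \WW$,
$1 \le i \le d$, such that the matrix $(f_i'f_j)$ is invertible on $\FF_0(\WW)$.
The same holds in $\CC_2$.
\end{lemma}

\begin{proof}
We may treat one simple factor at a time. The value of a central element at $a = 0$ is its
eigenvalue on the quantum Verma module of highest weight $-\rho$.
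The classical Verma module $M(-\rho)$ is a direct summand of $E_\lambda \otimes M(-\rho)$ with
multiplicity $d$. The inclusions and projections are induced by invariant elements of
$E_\lambda \otimes U(\g)$ and $E_\lambda^* \otimes U(\g)$ \cite[Theorem 3.5]{BG}.
Such elements are built from homomorphisms of finite dimensional modules with weights in $Q$
and from the Casimir tensor $\Omega$.

Treat $\mathsf q$ as a variable. Lift these homomorphisms over the local ring of $\Q[\mathsf q]$
at $\mathsf q = 1$, and lift $\Omega$ to $(\gamma - 1)/(\mathsf q^2 - 1)$.
Then $\det(f_i'f_j)$ is a rational function of $\mathsf q$ which is nonzero at $1$.
Our value of $\mathsf q$ is transcendental by the Gelfond--Schneider theorem, so the
determinant is defined and nonzero there.
\end{proof}

\subsection{Highest weight vectors}

Let $N$ be a $V$-module. Let $m \in N$ and $m' \in N'$ be annihilated by the weight lowering
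modes of $\WW$, and suppose that $m$ is an eigenvector of highest weight $a$.
Set $\xi(v) = \la m', Y(v,1)m \ra$ for $v \in V$. Then $\xi_X = \xi \circ i_X$ lies in
$\FF_a(X \boxtimes \bar X)$ for $X \in \CC_1$.

\begin{lemma}\label{lem:dinatural}
For each annular morphism $f : X \to X'$ of $\CC_1$, there is an annular morphism
$\bar f : \bar X' \to \bar X$ of $\CC_2$, independent of $N$, $m$, $m'$, such that
\[
  \xi_{X'}(f \boxtimes 1) = \xi_X(1 \boxtimes \bar f).
\]
\end{lemma}

\begin{proof}
The property is stable under sums and composites. For morphisms of $\CC_1$ it is the
dinaturality of $i_X$. For $u, u' \in V$, the series $\xi(Y(u,z-1)u')$ is an expansion of the
rational function $\la m', Y(u,z)Y(u',1)m \ra$, so it has no monodromy.
By Lemma \ref{lem:annular}, $\xi_{X_1 \boxtimes X_2}$ is fixed by
$\gamma_{X_1,X_2} \boxtimes \gamma_{\bar X_1, \bar X_2}$.
Thus for $f = \gamma_{X_1,X_2}^{\pm1}$ we can take
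$\bar f = \gamma_{\bar X_1, \bar X_2}^{\mp1}$.
\end{proof}

\begin{proposition}\label{prop:top}
\textup{(1)} If $\la m', m \ra \ne 0$, then $a \in \Lambda_w^\circ$ for some $w \in W$.

\textup{(2)} The conformal weight of an irreducible $V$-module is real and at least $h_{\min}$.

\textup{(3)} Up to isomorphism, at most one irreducible $V$-module has conformal weight
$h_{\min}$. Its top level is one dimensional.
\end{proposition}

\begin{proof}
Take $X = X' = \WW$ in Lemma \ref{lem:dinatural}. For each $p \in \C[Q]^W$ we obtain a fixed
$\bar p \in \C[Q]^W$ such that $p(\e_a^+) = \bar p(\e_a^- \circ \sigma)$ whenever
$\la m', m \ra \ne 0$. This applies to the top level of $V^\lambda$ in $N = V$.
There $\e_a^+ = \e_a^- \circ \sigma$, and these characters are Zariski dense as $\lambda$
varies. Hence $\bar p = p$. Since invariants separate $W$-orbits, (1) follows from
\eqref{eq:dual}. Applied to a top level, (1) shows that $a$ is real, which gives (2).

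We next claim that if $m$ and $m'$ both have highest weight $0$ and $\la m', m \ra = 0$, then
$\xi = 0$. Let $X = T_{\lambda,0}$. Let $\FF$ be the generalized eigenspace at $0$ of the left
action on $\FF_0(X \boxtimes \bar X)$. It contains $\xi_X$, and it has dimension $d^2$ by
Lemma \ref{lem:spec} (2). Take $f_i$, $f_i'$ for $X$ and $g_j$, $g_j'$ for $\bar X$ as in
Lemma \ref{lem:PRV}. The map
\[
  \FF \to \C^{d^2}; \quad \zeta \mapsto \big(\zeta(f_i \boxtimes g_j)\big)_{i,j}
\]
is surjective, since the images of $\FF_0(\WW)$ under the $f_i' \boxtimes g_j'$ lie in $\FF$.
Hence it is injective. Now $\xi_\WW = 0$, so $\xi_X(f_i \boxtimes 1) = 0$ by
Lemma \ref{lem:dinatural}. Thus $\xi_X = 0$, and the claim holds.

Let $N$ be irreducible of conformal weight $h_{\min}$. By (1), the only joint eigenvalue of
$A(\WW)$ on its top level is $0$. Choose an eigenvector $m'$ in the dual of the top level.
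If its kernel were nonzero, it would contain an eigenvector $m$, and the claim would contradict
the irreducibility of the top level over $A(V)$. So the top level is one dimensional.
Given two such modules $N_1$ and $N_2$, with $\la m_i', m_i \ra = 1$, apply the claim to
$m_1 + m_2$ and $m_1' - m_2'$ in $N_1 \oplus N_2$. It shows that the two top levels afford the
same character of $A(V)$. Hence $N_1 \cong N_2$.
\end{proof}

\section{Rationality of $V$}\label{sec:rational}

The modules for a simple self-dual $C_2$-cofinite vertex operator algebra of CFT-type form a
rigid braided finite tensor category \cite[Theorem 1.3]{M26}. In this section, we prove that
this category is semisimple for $V$. Let $K$ be its complexified Grothendieck ring, and let
$\FP : K \to \C$ be the Frobenius--Perron dimension.

\subsection{One-point functions on the torus}

Let $\mathcal B$ be the space of genus one one-point functions $f(v,\tau)$, $v \in V$.
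The modular transformation $S$ acts on it, and it contains the trace function $f_N$ of each
module $N$. Let $\PP$ be a projective generator. Each $f \in \mathcal B$ is the pseudo-trace
function $\Tr^\psi_\PP$ for a unique symmetric linear function $\psi$ on $\End\PP$
\cite{GZ, Mi}.

A generalized weight space is a functor of the form $\Hom(\PP', -)$ with $\PP'$ projective, and
\begin{equation}\label{eq:adj}
  \Hom(\PP', N \boxtimes \PP) = \Hom(N^* \boxtimes \PP', \PP)
\end{equation}
is projective over $\End\PP$. So $B_Nf = \Tr^\psi_{N \boxtimes \PP}$ is defined.
By exactness of the fusion product, this is an action of $K$ on $\mathcal B$, and
$B_Nf_V = f_N$. Natural endomorphisms of the identity functor also act on $\mathcal B$, by
insertion in the pseudo-trace. Set
\[
  [f] = \sum_L \Tr^\psi\big(\mathrm{id} \mid \Hom(\PP_L, \PP)\big)\, [L] \in K,
\]
where $L$ runs over the irreducible modules and $\PP_L$ is the projective cover.
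Then $[B_Nf] = [N][f]$ by \eqref{eq:adj}. Moreover, $f(\1,\tau)$ is a $q$-series with
coefficients in $\C[\tau]$, and its part of degree zero in $\tau$ is $\ch_{[f]}$.

The next lemma is the loop argument of Moore and Seiberg \cite{MS} and Huang \cite{H08},
carried out for pseudo-traces. See \cite{GR, M21} for closely related formulas.

\begin{lemma}\label{lem:loop}
For each module $N$, the operators $S^{\pm1}B_NS^{\mp1}$ are given by natural endomorphisms
$z_N^\pm$ of the identity functor. On a module $L$, the endomorphism $z_N^\pm$ factors through
$N^* \boxtimes N \boxtimes L$.
\end{lemma}

\begin{proof}
We use the following result of \cite{Fi}. The pseudo-trace of a product of two geometrically
modified intertwining operators at $z_1$, $z_2$ converges for $0 < \im(z_2 - z_1) < \im\tau$.
It continues to a multivalued function of $z = z_1 - z_2 \notin \Z + \Z\tau$, and near $z = 0$
it equals the pseudo-trace of the corresponding iterate.

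Let $\mathcal E$ be the intertwining operator of the evaluation
$\mathrm{ev} : N^* \boxtimes N \to V$. For $f = \Tr^\psi_\PP$, consider
$f(\mathcal E(u', z)u, \tau)$. By associativity, it is the pseudo-trace over $\PP$ of a product
$\YY_1(u')\YY_2(u)$ with intermediate module $N \boxtimes \PP$.
Continue it along the segment from $0$ to a point $\varpi \in \{\pm1, -\tau\}$.
We check below that its expansion at $\varpi$ comes from a one-point function on
$N^* \boxtimes N$. Pulling this back along a fixed morphism $V \to N^* \boxtimes N$ defines an
operator on $\mathcal B$.

Let $\varpi = -\tau$. By cyclicity, the function is the pseudo-trace over $N \boxtimes \PP$ of
$\YY_2(u)\YY_1(u')$, with $u'$ at $z_1 + \tau$. This product corresponds to
\[
  1 \boxtimes \mathrm{ev} \boxtimes 1 :
  N \boxtimes N^* \boxtimes N \boxtimes \PP \to N \boxtimes \PP.
\]
Its composite with the coevaluation is the identity. So, taking the fixed morphism to be the
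coevaluation followed by the appropriate braiding, we obtain the operator $B_N$.

Let $\varpi = \pm1$. The continuation only changes the branch of $\YY_1$. The result is the
pseudo-trace over $\PP$ attached to another morphism
$N^* \boxtimes N \boxtimes \PP \to \PP$, natural in $\PP$. For any choice of branches, its
pullback is therefore a natural endomorphism which factors as stated.

Finally, $S^{\pm1}$ carry the segment $[0, -\tau]$ to the segments from $0$ to $\pm 1$, in some
order. They rescale the insertions by operators of the form $e^{sL(0)}$, which commute with
morphisms and are compatible with intertwining operators. Thus they conjugate the first
operator into operators of the second kind.
\end{proof}

The leading term of $\ch_V(-1/\tau)$ shows that some module has conformal weight $h_{\min}$.
Let $\St$ be the irreducible one, which is unique by Proposition \ref{prop:top}.

\begin{lemma}\label{lem:FP}
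For $Z \in K$, we have $q^{r/24}\ch_Z(-1/\tau) \to \kappa\FP(Z)$ as
$\tau \to \sqrt{-1}\infty$.
\end{lemma}

\begin{proof}
For $f \in \mathcal B$, let $\mathrm{lc}(f) \in \C[\tau]$ be the coefficient of $q^{-r/24}$ in
$f(\1,\tau)$. By Proposition \ref{prop:top}, no smaller exponent occurs, and $\mathrm{lc}(f)$
depends only on the component of $f$ in the block of $\St$.
We have $Sf_Z = z_Z^+Sf_V$ and $\mathrm{lc}(Sf_V) = \kappa$.

Let $R \in K$ be the Frobenius--Perron eigenvector with $\FP(R) = 1$. It has positive
coefficients, and $ZR = \FP(Z)R$. Then $z_R^+$ is an idempotent operator, so it is the
projection onto a sum of blocks. On the imaginary axis, $\ch_R$ dominates a positive multiple
of $\ch_V$. Hence $\mathrm{lc}(z_R^+Sf_V) \ne 0$, and the block of $\St$ belongs to this sum.
Thus $\mathrm{lc} \circ z_R^+ = \mathrm{lc}$, and
\[
  \mathrm{lc}(Sf_Z) = \mathrm{lc}(z_R^+z_Z^+Sf_V) = \FP(Z)\,\mathrm{lc}(z_R^+Sf_V)
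  = \kappa\FP(Z). \qedhere
\]
\end{proof}

\subsection{Galois conjugation}

Let $\varsigma$ be any automorphism of $\C$ with $\varsigma(\ve) = \ve^{-1}$. Since
\[
  \det(\ve^{-1} - \bar w) = (-\ve)^{-\ell} \det\bar w \, \det(\ve - \bar w),
\]
it follows from \eqref{eq:delta} that
\begin{equation}\label{eq:Galois}
  \varsigma\big((-1)^w\delta_w\big) = \beta\,\delta_w
\end{equation}
for a constant $\beta \ne 0$ independent of $w$. Set
\[
  \Theta(\tau) = \frac{1}{|W|\,\eta^r} \sum_{w \in W} \sum_{a \in \Lambda_w} q^{|a|^2/2}
  = q^{-r/24}(1 + O(q)).
\]
By \eqref{eq:chU}, \eqref{eq:Galois}, and Poisson summation, applying $\varsigma$ to the
coefficients of the $q$-series $\ch_U(-1/\tau)$ gives $\beta\,\Theta(-1/\tau)$.

\begin{theorem}\label{thm:rational}
$V$ is strongly rational.
\end{theorem}

\begin{proof}
Lemma \ref{lem:FP} gives $\FP(U) = 1$, so $U$ is irreducible and invertible.
Let $\gamma(N)$ be the scalar by which $z_N^-$ acts on $U$. Then
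$B_NSf_U = Sz_N^-f_U = \gamma(N)Sf_U$. So $Z = [Sf_U]$ satisfies
\[
  [N]Z = \gamma(N)Z, \qquad \ch_Z(\tau) = \ch_U(-1/\tau).
\]
Apply $\varsigma$ to the coefficients of $Z$. The fusion rules and the dimensions of weight
spaces are integers, so
\[
  [N]\,\varsigma Z = \varsigma(\gamma(N))\,\varsigma Z, \qquad
  \ch_{\varsigma Z}(-1/\tau) = \beta\,\Theta(\tau).
\]
By Lemma \ref{lem:FP}, $\FP(\varsigma Z) = \beta/\kappa \ne 0$. Applying the homomorphism $\FP$
to the first equation, we obtain
\begin{equation}\label{eq:gammaFP}
  \varsigma(\gamma(N)) = \FP(N).
\end{equation}
In particular, $\gamma(\PP) \ne 0$. By Lemma \ref{lem:loop}, the identity of $U$ factors through
the projective module $\PP^* \boxtimes \PP \boxtimes U$. Hence $U$ is projective, and so is
$V = U^* \boxtimes U$. By rigidity every module is projective. Since $V$ is $C_2$-cofinite,
it is rational; see \cite[Proposition 3.4]{DJX}.
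\end{proof}

\begin{theorem}\label{thm:dim}
\textup{(1)} $\ch_\St = \Theta$ and $\FP(\St) = \ve^{N_0}$. The effective central charge of $V$
is $n\ell$.

\textup{(2)} The modular tensor category of $V$-modules has Frobenius--Perron dimension
$f_0^{\,n}\ve^{-\dim\g_0}G(\ve)^2$.

\textup{(3)} The Frobenius--Perron dimensions of the modules generate $\Q(\ve)$.
The Galois conjugate of the category by $\varsigma$ is pseudo-unitary.
\end{theorem}

\begin{proof}
Now $S$ is a symmetric matrix on $K$, and $S^2$ is the contragredient \cite{H08}.
Lemma \ref{lem:FP} says that $S_{N,\St} = \kappa\FP(N)$. The module $\St$ is self-dual by
uniqueness, so $\kappa^2\sum_N \FP(N)^2 = 1$. This is (2).
The Frobenius--Perron eigenvector is unique up to a scalar, so $\varsigma Z$ is proportional to
$S[\St]$. Comparing leading coefficients of characters, we get
\begin{equation}\label{eq:SSt}
  \varsigma(S[U]) = \beta\, S[\St].
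\end{equation}
Then (1) follows from \eqref{eq:Molien}.
Equation \eqref{eq:gammaFP} holds for every choice of $\varsigma$, so $\FP(N) \in \Q(\ve)$,
and $\FP(\St)$ generates this field. Since $U$ is invertible, $S_{U,N}/S_{U,V}$ is a root of
unity times the categorical dimension $\dim N$. Both numbers are real, the first being
$\varsigma^{-1}\FP(N)$ by \eqref{eq:SSt}. Thus $\varsigma(\dim N)^2 = \FP(N)^2$, which
proves (3).
\end{proof}

\section{Irreducible $V$-modules in general position}\label{sec:DL}

In this section, we refine characters by keeping track of the action of $\WW$.
We say that $a \in \Lambda_w^\circ$ is \emph{in general position} if no nontrivial element of
$W$ fixes it modulo $t^{1/2}P + t^{-1/2}P$.

Let $a$ be such a point, and let $a' = a + t^{1/2}\al - t^{-1/2}\al' \in a + \Gamma$.
For the transpose of $J_{w'}$ we have
\[
  J_{w'}^{\mathsf T}a' \equiv J_{w'}^{\mathsf T}a + t\big(\al - (w'\sigma)^{-1}\al'\big)
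  \pmod P.
\]
If $a' \in \Lambda_{w'}^\circ$, then it follows that
$(w^{-1} - w'^{-1})a \in t^{1/2}P + t^{-1/2}P$. So $w' = w$, and then $\al' = w\sigma\al$.
That is,
\begin{equation}\label{eq:class}
  (a + \Gamma) \cap \Lambda_w^\circ = a + \Lambda_w, \qquad
  (a + \Gamma) \cap \Lambda_{w'}^\circ = \emptyset \quad (w' \ne w).
\end{equation}

For a $V$-module $N$, write $[N] = \sum_{a \in \h/W} m_N(a)[\pi_a]$ over $\WW$.
We regard this as a $W$-invariant measure $\Ch N$ which gives the orbit $Wa$ total mass
$m_N(a)$. Apply Proposition \ref{prop:top} (1) to the top level of each block of $N$.
By (5) of Section \ref{subsec:W}, $\Ch N$ is supported on $\bigcup_w \Lambda_w^\circ$.
A block involves at most $|W|$ orbits, as the pair $\e_a^\pm$ determines $a$.
Inverting a unitriangular matrix of this size, whose entries are bounded by dimensions of weight
spaces, we get $|m_N(a)| \le e^{o(|a|^2)}$.

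\begin{lemma}\label{lem:Fourier}
\textup{(1)} $\Ch(S[N])$ is the Fourier transform of $\Ch N$, when both are tested on the
functions $p(a)e^{\la y, a \ra - \pi|a|^2}$ with $p$ a polynomial and $y \in \h$.

\textup{(2)} If $N$ is irreducible, then $\Ch N$ is supported on one class $W(a + \Gamma)$.

\textup{(3)} If $a \in \Lambda_w^\circ$ is in general position, then $m_N$ is constant on
$a + \Lambda_w$.
\end{lemma}

\begin{proof}
For $v \in \WW$, the one-point function of $\pi_a$ at $\tau = \sqrt{-1}$ is an invariant
polynomial times $e^{-\pi|a|^2}$. The top degree part is a fixed multiple of $\bar v$, so all
invariant polynomials occur. On Heisenberg one-point functions, $S$ acts as the Fourier
transform in $a$ \cite{DMN}; the shift of the conformal vector is absorbed in our labeling of
$\pi_a$. This gives (1) for $y = 0$, after averaging $p$ over $W$.
Both sides are entire in $y$ with the same Taylor coefficients, so (1) holds in general.

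Let $N_1$ and $N_2$ be the summands of $N$ belonging to two classes, and suppose that
$V^\lambda$ maps $N_1$ nontrivially to $N_2$. Divide $N_1$ by the kernel of this intertwining
operator, and take an eigenvector of least weight, of highest weight $a$, in the quotient.
The least weight space of the image of the submodule it generates gives a nonzero joint
eigenvector in $\FF_a(V^\lambda)$. By Lemma \ref{lem:spec} (2), the two classes coincide.
This proves (2).

For $\lambda \in Q$, the function $\sum_{\al \in W\lambda}(\e_a^+(\al) - \e_a^-(\sigma\al))$ of
$a$ vanishes on the support of $\Ch(S[N])$. Our test functions determine the measures in
question. So (1) shows that the point masses $\nu(y)$ of $\Ch N$ satisfy
\[
  \sum_{\al \in W\lambda} \nu(y + t^{1/2}\al)
  = \sum_{\al \in W\lambda} \nu(y + t^{-1/2}\sigma\al).
\]
Take $y = a - t^{1/2}\lambda$. By \eqref{eq:class}, only one term survives on each side, and
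we obtain $\nu(a) = \nu(a - J_w\lambda)$. This proves (3).
\end{proof}

\begin{theorem}\label{thm:DL}
Let $a \in \Lambda_w^\circ$ be in general position.

\textup{(1)} Exactly one irreducible $V$-module $R_{w,a}$ has $\pi_a$ as a $\WW$-subquotient, and
\[
  R_{w,a} \cong \bigoplus_{a' \in a + \Lambda_w} \pi_{a'}
\]
as $\WW$-modules.

\textup{(2)} $\FP(R_{w,a}) = \ve^{-N_0}G(\ve)/\det(\ve - \bar w)$.

\textup{(3)} If $a' \in \Lambda_{w'}^\circ$ is also in general position, then
\[
  S_{R_{w,a}, R_{w',a'}} = \delta_w \sum_{u \in W,\ ua' \in \Lambda_w^\circ}
  e^{-2\pi\sqrt{-1}\la a, ua' \ra}.
\]
\end{theorem}

\begin{proof}
All Fock modules in the class of $a$ are irreducible, and distinct ones lie in distinct blocks.
Let $N$ be irreducible with $m_N(a) \ne 0$. By Lemma \ref{lem:Fourier} and \eqref{eq:class},
$[N] = m_N(a)\sum_{a' \in a + \Lambda_w}[\pi_{a'}]$. Poisson summation then gives
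$S_{N,\St} = m_N(a)\delta_w$.

On the other hand, \eqref{eq:chU}, \eqref{eq:Galois}, \eqref{eq:SSt}, and
Lemma \ref{lem:Fourier} (1) show that the restriction of $S[\St]$ to $\WW$ is
\[
  \frac{1}{|W|} \sum_{w'} \delta_{w'} \sum_{a' \in \Lambda_{w'}^\circ} [\pi_{a'}].
\]
Each of the $|W|$ points of $Wa$ lies on exactly one of these lattices, which is conjugate to
$\Lambda_w^\circ$. So the coefficient of $[\pi_a]$ is $\delta_w$. Therefore
\[
  \delta_w = \sum_N S_{\St,N}\, m_N(a) = \delta_w \sum_N m_N(a)^2,
\]
and (1) follows. We get $\FP(R_{w,a}) = \delta_w/\kappa$, which is (2).
The assertion (3) follows from (1) by Poisson summation.
\end{proof}

\begin{remark}
Let $n = 1$ and $b_1 \to \infty$. Fix $w \in W$, $1 \ne u \in W$, and $\lambda \in P$ with
$u\lambda \ne \lambda$. The vector $t^{1/2}(u-1)(J_w^{\mathsf T})^{-1}\lambda$ tends to
$(u-1)\lambda$, while its Galois conjugate tends to $0$. So it eventually lies outside $P + tP$.
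Hence the points of $\Lambda_w^\circ$ fixed by $u$ modulo $t^{1/2}P + t^{-1/2}P$ form a subgroup
whose index tends to infinity. It follows that the share of the modules $R_{w,a}$ in the
Frobenius--Perron dimension of the category tends to $1$.
\end{remark}

\appendix

\section{Growth of the vacuum block}\label{app}

This appendix supplies the lower bound used in Theorem \ref{thm:C2}. The proof uses the
dynamical Knizhnik--Zamolodchikov equations, in the spirit of the fusion operators of
Toledano Laredo \cite{TL}. Only one simple factor is involved, so we let $\g$ be simple and $t$
a scalar.

\begin{proposition}\label{prop:growth}
Let $x \in \h$ and $\lambda \in Q_+$, and assume that $\re\la \al, x \ra < \re\la \lambda, x \ra$
for every weight $\al \ne \lambda$ of $E = E_\lambda$. Let $X = T_{\lambda,0}$, and let
$\mathcal E$ be a nonzero intertwining operator from $X \times X^*$ to $\WW$.
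Let $\chi(v) = \bar v(x)$, and let $g(z)$ be the restriction of $\chi(\mathcal E(\cdot, z)\cdot)$
to $X^0 \otimes (X^*)^0$. Then there is a constant $C$ such that
\[
  \|g(z)\| \ge z^{-C} \exp\big(t^{1/2}\re\la \lambda, x \ra\, z\big)
\]
for all large real $z$.
\end{proposition}

\begin{proof}
We first pass to the affine algebra. Let $s \in \mathcal S \subset \g$ correspond to $x$.
Evaluation at $s$, with the ghosts sent to zero, is a character of the $C_2$-algebra of the BRST
complex, and it induces $\chi$ on cohomology. The intertwining operator from the two Weyl modules
to the vacuum module induces a multiple of $\mathcal E$. Evaluating it at $s$ on the top levels
gives a function $\psi_s(z) \in (E \otimes E^*)^*$. By the Sugawara construction,
\[
  \psi_s' = \psi_s \circ (ts \otimes 1 + t\Omega/z), \qquad
  \psi_s = z^{-tc_\lambda}(\mathrm{ev} + O(z)),
\]
where $c_\lambda = \la \lambda, \lambda + 2\rho \ra$. These conditions determine $\psi_s$,
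since $\Omega$ has rational eigenvalues and $t$ is irrational.

Represent bases of $X^0$ and $(X^*)^0$ by cocycles. Their values at $s$ are bases of $E$ and
$E^*$, by (3) of Section \ref{subsec:W}. In these bases, \eqref{eq:Ward} for the currents and
ghosts gives $g = (1 + O(1/z))\psi_s$, up to a nonzero constant.
The operator $L(-1)$ acts on $X_x \cong E$ as $ts$, for every $\lambda$.
So the semisimple part of $ts$ is conjugate to $y = t^{1/2}x$ by Lemma \ref{lem:spec} (3).
There is a cocharacter which fixes the semisimple part and contracts the nilpotent part.
The component of $\psi_s$ of weight zero for it is the solution attached to the semisimple part.
After transposing by the contravariant form, it is therefore enough to prove the bound for the
solution
\[
  \psi' = (y_1 + t\Omega_{12}/u)\psi, \qquad \psi(u) = u^{-tc_\lambda}(\mathrm{coev} + O(u))
\]
in the zero weight space of $E \otimes E^*$. Subscripts indicate tensor factors.

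On the weight $\lambda$ subspace of $E \otimes E^* \otimes E$, consider the compatible equations
\begin{equation}\label{eq:KZ}
\begin{split}
  \partial_u\Psi &= \Big(y_1 + \frac{t\Omega_{12}}{u} + \frac{t\Omega_{13}}{u+v}\Big)\Psi,\\
  \partial_v\Psi &= \Big(-y_3 + \frac{t\Omega_{23}}{v} + \frac{t\Omega_{13}}{u+v}\Big)\Psi.
\end{split}
\end{equation}
Let $e_\lambda \in E$ be a highest weight vector, and let $\Pi$ project the third factor onto
$\C e_\lambda$. Set $\Phi = e^{\la \lambda, y \ra v}\Psi$. The leading matrix of the second
equation for $\Phi$ is diagonal. It vanishes on the image of $\Pi$, and its other eigenvalues
have positive real part. Moreover, $\Pi(\Omega_{13} + \Omega_{23})\Pi = 0$.
By Levinson's theorem, for each $u$ this equation has a unique solution with
$\Phi \to \psi(u) \otimes e_\lambda$ as $v \to +\infty$. It is holomorphic in $u$, and by
compatibility and uniqueness it also satisfies the first equation.

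There are constants $R$ and $C$, independent of real $u \ge 1$, such that
$\|(1 - \Pi)\Phi\| \le Cv^{-1}\|\Pi\Phi\|$ for $v \ge R$.
Indeed, for large $R$ and $C$ the opposite inequality is preserved as $v$ increases, and it forces
$\Phi$ to grow exponentially. Consequently
\[
  \big|\partial_v \log\|\Pi\Phi\|\big|
  \le C'\Big(\frac1v - \frac1{u+v}\Big) + \frac{C'}{v^2}.
\]
Integrating from $R$ to $\infty$, we obtain
\begin{equation}\label{eq:compare}
  \|\Psi(u,R)\| \le C''u^{C''}\|\psi(u)\|, \qquad u \ge 1.
\end{equation}

It remains to bound $\Psi$ from below. By uniqueness, the monodromy of $\Psi$ around $u = 0$ is
the scalar $e^{-2\pi\sqrt{-1}tc_\lambda}$. Since $t$ is irrational, this says that $\Psi$ lies in
the channel where the first two factors fuse to the trivial module.
Consider its component in the channel where the last two factors fuse to the trivial module.
By \eqref{eq:KZ} and the condition on weights, the leading term of this component at $v = 0$ is
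\begin{equation}\label{eq:lead}
  \beta_0\, v^{-tc_\lambda} e^{\la \lambda, y \ra u}\, e_\lambda \otimes \mathrm{coev}
\end{equation}
for a constant $\beta_0$, and the component vanishes if $\beta_0 = 0$.

Expand $\Psi$ in homogeneous functions of $(u,v)$. A term of least degree is a nonzero solution of
\eqref{eq:KZ} with $y = 0$, lying in the first of the two channels. If $\beta_0 = 0$, it has no
component in the second. But the equations with $y = 0$ define the associator of the
Kazhdan--Lusztig category, and the entry of the associator between these two channels is nonzero
because that category is rigid \cite{KL}. Hence $\beta_0 \ne 0$.

The coefficient in \eqref{eq:lead} is recovered from the values of $\Psi$ on finitely many turns
of the circle $|v| = R$. For large $u$, these values are bounded by a constant times
$\|\Psi(u,R)\|$. So $\|\Psi(u,R)\|$ is at least a positive constant times
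$e^{\re\la \lambda, y \ra u}$. Together with \eqref{eq:compare}, this proves the proposition.
\end{proof}

\end{document}
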